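\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Mod{{\rm Mod}}
\newcommand\Aut{{\rm Aut}}
\newcommand\GL{{\rm GL}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}

\title{Building Classifying Spaces of Mapping Class Groups from Boundedly Many Cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Mod_{g,b}$ be the mapping class group of a closed oriented surface of
genus $g$ with $b$ punctures. Answering a question of Luo, Brendle and Farb
(for $b\leq 1$) and Kassabov (in general) showed that for $g\geq 3$ this group
is generated by a number of involutions which depends neither on $g$ nor on
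$b$. We prove that there is a universal bound in every dimension: for all $g$
and $b$ the group $\Mod_{g,b}$ has a classifying space with at most $C_k$ cells
of dimension $k$, where $C_k$ depends only on $k$. The same holds for the braid
groups, for $\GL_n(\Z)$ and for $\Aut(F_n)$. We then show that every nontrivial
irreducible finite dimensional representation $V$ of $\Mod_{g,0}$, over any
field, satisfies $\dim H^k(\Mod_{g,0};V)\leq D_k\,g^{-1}(\log g)^k\dim V$. For
odd $k\geq 3$ this is best possible up to the logarithmic factor.
\end{abstract}

\section{Introduction}

Let $\Sigma^r_{g,b}$ be a compact connected oriented surface of genus $g$ with
$r$ boundary components and $b$ punctures, which we regard as marked points.
Its mapping class group $\Mod(\Sigma^r_{g,b})$ consists of the isotopy classes
of orientation-preserving homeomorphisms which are the identity on the boundary
and may permute the punctures. We write $\Mod_{g,b}$ when $r=0$, and we put
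$\Gamma_g=\Mod(\Sigma^1_{g,0})$. A classifying space of a group $G$ is a
connected CW complex $BG$ with fundamental group $G$ and contractible universal
cover. If it has one vertex, then its $1$-cells are generators of $G$, its
$2$-cells are defining relations, its $3$-cells are identities among the
relations, and so on.

The classical generating sets of $\Mod_{g,b}$ consist of twists, and they grow
with the surface. This growth can be avoided: Wajnryb~\cite{Wa2} generated
$\Mod_{g,0}$ by two elements. Luo~\cite{Luo} asked whether the number of
torsion elements or involutions needed to generate $\Mod_{g,b}$ can be bounded
independently of $g$ and $b$. Brendle and Farb~\cite{BF} obtained such a bound
for $b\leq 1$, and Kassabov~\cite{Ka} obtained one for all $b$ and all
$g\geq 3$, with four involutions when $g>7$. Later Korkmaz~\cite{Ko} generated
$\Mod_{g,0}$ by three involutions for $g\geq 8$, and Guo and Sun~\cite{GS}
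showed that four are needed for $g=3$.

These results concern the $1$-skeleton of a classifying space. Every mapping
class group is of type $F_\infty$, that is, it has a classifying space with
finitely many cells in each dimension (see~\cite{Ha2,Iv}). However, the size
of the standard models grows with the surface. This is visible already in the
presentations of Wajnryb~\cite{Wa1} and of Labru\`ere and Paris~\cite{LP}, in
which the number of relations is quadratic in $g+b$. On the other hand, Harer's
stability theorem~\cite{Ha1} says that $H_k(\Mod_{g,0};\Z)$ does not depend on
$g$ when $g$ is large compared to $k$, so ordinary homology does not force any
growth.

Our main result is that the universal bound for the number of generators is
the first case of a bound which holds in all dimensions.

\begin{theorem}
\label{main}
There are integers $C_0,C_1,C_2,\dots$ such that for all $g\geq 0$ and
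$b\geq 0$ the group $\Mod_{g,b}$ has a classifying space which, for every $k$,
has at most $C_k$ cells of dimension $k$. The same is true for
$\Mod(\Sigma^r_{g,b})$, with constants which depend only on $k$ and $r$.
\end{theorem}

In particular $\dim H^k(\Mod_{g,b};V)\leq C_k\dim V$ for every finite
dimensional representation $V$ over every field. When there are no punctures we
can say more: in large genus, only the invariant vectors contribute a definite
proportion of $\dim V$.

\begin{theorem}
\label{twisted}
For every $k\geq 1$ there is a constant $D_k$ with the following property. Let
$g\geq 3$, let $G$ be $\Mod_{g,0}$ or $\Gamma_g$, and let $V$ be a finite
dimensional representation of $G$ over a field $\F$. Then
$$
\dim H^k(G;V)\ \leq\ \dim H^k(G;\F)\cdot\dim V^G
+D_k\,\frac{(\log g)^k}{g}\,\dim V .
$$
\end{theorem}

By Shapiro's lemma this gives a bound which is uniform over all subgroups of
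finite index.

\begin{corollary}
If $g\geq 3$, $k\geq 1$ and $\Lambda$ has finite index in $\Mod_{g,0}$, then for
every field $\F$
$$
\dim H^k(\Lambda;\F)\ \leq\ \dim H^k(\Mod_{g,0};\F)
+D_k\,\frac{(\log g)^k}{g}\,[\Mod_{g,0}:\Lambda].
$$
\end{corollary}

The main step in the proof of Theorem~\ref{main} is a general criterion
(Theorem~\ref{criterion}), which applies to other classical families as well.

\begin{theorem}
\label{others}
The braid groups $B_n$, the groups $\GL_n(\Z)$ and the groups $\Aut(F_n)$ have
classifying spaces in which the number of $k$-cells is bounded in terms of $k$
alone.
\end{theorem}

\begin{remark}
The constants $C_k$ cannot be bounded independently of $k$, because the stable
rational cohomology of $\Mod_{g,0}$ contains a polynomial algebra on infinitely
many generators~\cite{Mi}. It is also essential that the punctures may be
permuted. The pure mapping class group of a sphere with $b\geq 3$ punctures has
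abelianization of rank $b(b-3)/2$. For the same reason the constants have to
depend on $r$.
\end{remark}

\begin{remark}
Theorem~\ref{main} is not a formal consequence of homological stability. The
free products of $n$ copies of a nontrivial acyclic group all have the same
homology, but they need at least $n$ generators.
\end{remark}

\begin{remark}
Let $V$ be the first rational homology of the closed surface, so that
$\dim V=2g$. By Looijenga's computation~\cite{Lo}, $H^k(\Mod_{g,0};V)\neq 0$
for every odd $k\geq 3$ and all large $g$. Hence the factor $1/g$ in
Theorem~\ref{twisted} cannot be improved in these degrees.
\end{remark}

The idea of the proof is as follows. Let $A\subset\Gamma_g$ be the mapping
class group of a subsurface of genus about $g/4$. By induction on $k$ we show
that, through dimension $k$, the space $B\Gamma_g$ is obtained from $BA$ by
attaching boundedly many cells. The group $\Gamma_g$ contains two commuting
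conjugates of $A$. This allows us to replace the $k$-cells of $BA$ two at a time
by single cells, again at a bounded cost. So $\Gamma_g$ needs at most half as
many cells as $A$, plus a constant, and such a recursion has only bounded
solutions.

The closest earlier results that we know are those of Guralnick, Kantor,
Kassabov and Lubotzky~\cite{GKKL1,GKKL2}. They bounded the number of relations
of the nonabelian finite simple groups other than ${}^2G_2(q)$, and the ratio
$\dim H^2(G;V)/\dim V$ for all finite simple groups. Savings in the number of
relations of direct powers were studied by Bridson~\cite{Bri}. Assembling a
classifying space from those of stabilizers is standard
(see~\cite[Chapters 6 and 7]{Ge}). Ab\'ert, Bergeron, Fr\c{a}czyk and
Gaboriau~\cite{ABFG} used it to prove that homology in a range of degrees grows
sublinearly along Farber sequences in a fixed mapping class group. The
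splitting complexes that we use come from work on homological stability by
Charney~\cite{Ch}, Hepworth~\cite{He}, and Galatius, Kupers and
Randal-Williams~\cite{GKR}.

\section{Counting cells}

All spaces have the homotopy type of CW complexes. A map is $k$-connected if
its homotopy fibres are $(k-1)$-connected. We write $|X|$ for the number of
cells of a finite complex $X$.

A \emph{model} for a map $f:Y\to Z$ is a relative CW complex $(Y',Y)$ together
with a homotopy equivalence $Y'\to Z$ which extends $f$. Let $c_k(Z,Y)$ be the
least number of relative cells of dimension at most $k$ in a model for $f$. This
number depends only on the homotopy class of $f$, and it does not change when
$Y$ or $Z$ is replaced by an equivalent space. It is zero if $f$ is
$k$-connected or if $k<0$. We put
$$
c_k(Z)=c_k(Z,\emptyset)\qquad\mbox{and}\qquad c_k(G)=c_k(BG).
$$
For connected $Z$ the minimum is attained by a complex with one vertex, since
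we can collapse a maximal tree.

\subsection{Standard estimates}

\begin{lemma}
\label{triangle}
For any maps $X\to Y\to Z$ we have:

a) $c_k(Z,X)\leq c_k(Z,Y)+c_k(Y,X)$;

b) $c_k(Z,Y)\leq c_k(Z,X)+c_{k-1}(Y,X)$;

c) $c_k(Z,Y)\leq c_k(Z,X)+c_{k-1}(X)+c_{k-1}(Y)$.
\end{lemma}
\begin{proof}
For a), attach the cells of a model for $Y\to Z$ to a model for $X\to Y$, using
cellular approximation. For b), replace $Y$ and $Z$ by models relative to $X$,
and make the map $Y\to Z$ cellular and equal to the identity on $X$. Its mapping
cylinder relative to $X$ is a model for $Y\to Z$. The relative cells of this
model are the cells of $(Z,X)$ and the products $e\times(0,1)$, where $e$ is a
cell of $(Y,X)$. Finally, b) applied to $\emptyset\to X\to Y$ gives
$c_{k-1}(Y,X)\leq c_{k-1}(Y)+c_{k-2}(X)$, and c) follows.
\end{proof}

We call a cellular action \emph{rigid} if the stabilizer of each cell fixes
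that cell pointwise.

\begin{lemma}
\label{rebuild}
Let $k\geq 1$.

a) Suppose that $G$ acts rigidly on a $(k-1)$-connected complex $K$. Let $v$ and
$\sigma$ run over representatives of the orbits of vertices and of all cells.
Then
$$
c_k\Big(BG,\bigsqcup_v BG_v\Big)\leq\sum_{\dim\sigma\geq 1}c_{k-1}(G_\sigma)
\qquad\mbox{and}\qquad
c_k(G)\leq\sum_\sigma c_k(G_\sigma).
$$

b) If $F\to E\to B$ is a fibration with connected base, then
$c_k(E)\leq c_k(B)\,c_k(F)$.

c) If $X$ and $Y$ are connected, then
$c_k(X\times Y,X\sqcup Y)\leq c_{k-1}(X)\,c_{k-1}(Y)$.
\end{lemma}
\begin{proof}
a) Let $E_p=EG\times_GK^{(p)}$. Then $E_0=\bigsqcup_vBG_v$, and the map
$E_k\to BG$ is $k$-connected because its fibre is $K^{(k)}$. The space $E_p$ is
obtained from $E_{p-1}$ by attaching $BG_\sigma\times D^p$ along
$BG_\sigma\times S^{p-1}$, once for each orbit of $p$-cells. Here we may use any
model of $BG_\sigma$, so that
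$c_k(E_p,E_{p-1})\leq\sum_{\dim\sigma=p}c_{k-p}(G_\sigma)$. Now apply
Lemma~\ref{triangle}~a).

b) The proof is the same: over each $p$-cell of $B$ one attaches, up to
homotopy, a copy of $F\times D^p$.

c) Take models with one vertex which realize $c_{k-1}(X)$ and $c_{k-1}(Y)$. Up
to homotopy, $X\times Y$ is obtained from $X\sqcup Y$ by attaching one edge and
the products $e\times e'$ of cells of positive dimension. If such a product has
dimension at most $k$, then both factors have dimension at most $k-1$.
\end{proof}

We will use part b) in two situations. If $N$ is normal in $G$, there is a
fibration $BN\to BG\to B(G/N)$. If $Z\cong\Z^j$ is central in $G$, there is a
fibration
\begin{equation}
\label{central}
BG\to B(G/Z)\to K(\Z^j,2)=(\mathbb{CP}^\infty)^j .
\end{equation}

\begin{lemma}
\label{trade}
Let $k\geq 1$, let $X$ be a finite connected complex of dimension at most
$k-1$, and let $X\to BG$ be $(k-1)$-connected. If $c_k(G)$ is finite, then this
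map can be made $k$-connected by attaching to $X$ at most $c_k(G)+|X|$ cells,
all of dimension $k$.
\end{lemma}
\begin{proof}
By Lemma~\ref{triangle}~b) we have $c_k(BG,X)\leq c_k(G)+|X|$. So we can attach
at most this many cells, of dimension at most $k$, and obtain a $k$-connected
map $X'\to BG$. The pair $(X',X)$ is $(k-1)$-connected. Whitehead's cell
trading~\cite[(7.3)]{Co} replaces, successively for $i=0,\dots,k-1$, each
relative $i$-cell by one relative $(i+2)$-cell, without changing the homotopy
type relative to $X$. After that all relative cells have dimension $k$ or
$k+1$, and we discard those of dimension $k+1$.
\end{proof}

Starting from a point and applying the lemma for $k=1,2,\dots$, we see that the
different dimensions can be treated separately.

\begin{corollary}
\label{onecomplex}
Suppose that for each $k$ the numbers $c_k(G)$ are bounded as $G$ runs over some
family of groups. Then there are integers $C_k$ such that each $G$ in the family
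has a classifying space with at most $C_k$ cells of dimension $k$, for all $k$
at once.
\end{corollary}

\subsection{Halving the number of cells}

The next lemma is the source of all our savings.

\begin{lemma}
\label{halving}
Let $k\geq 2$, and let $\varphi:A\times A\to G$ be a homomorphism such that
$a\mapsto\varphi(a,1)$ and $a\mapsto\varphi(1,a)$ differ by an inner
automorphism of $G$. Let $BA\to BG$ be induced by the first of these. Suppose
that $c_k(A)$ is finite, that $c_{k-1}(A)\leq M$ and $c_k(BG,BA)\leq M$, and
that $H_k(A;\Z)$ can be generated by $M$ elements. Then
$$
c_k(G)\leq\tfrac12\,c_k(A)+9M^2 .
$$
\end{lemma}
\begin{proof}
Let $X$ be the $(k-1)$-skeleton of a classifying space of $A$, chosen with one
vertex $*$ and with $|X|\leq M$. Put $\pi=\pi_1(X)$ and
$$
D=\ker\big(\pi_{k-1}(X)\to\pi_{k-1}(BA)\big).
$$
The group $\pi$ acts on $D$. If $k=2$, then $\pi$ is free and acts by
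conjugation on its normal subgroup $D$. If $k\geq 3$, then $\pi=A$ and $D$ is
the module of cellular $(k-1)$-cycles of the universal cover of $X$. We write
$D$ multiplicatively in both cases.

By Lemma~\ref{trade} there is a $k$-connected map $X'\to BA$, where $X'$ is
obtained from $X$ by attaching at most $c_k(A)+M$ cells of dimension $k$. The
$\pi$-translates of their attaching maps generate $D$. We list these attaching
maps, adding a trivial one if necessary, as
$$
x_1,\dots,x_t,\ y_1,\dots,y_t,\qquad\mbox{where}\quad t\leq\tfrac12c_k(A)+M .
$$
Let $D_\pi$ be the largest quotient of $D$ on which $\pi$ acts trivially. It is
abelian, and there is an exact sequence
$$
0\to H_k(A;\Z)\to D_\pi\to H_{k-1}(X;\Z).
$$
For $k=2$ this is Hopf's formula, and for $k\geq 3$ it follows by dimension
shifting (see~\cite[II.5]{Br}). The last group is free abelian of rank at most
$M$. Hence there are $z_1,\dots,z_{2M}\in D$ whose images generate $D_\pi$.

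Let $i,j:X\to X\times X$ be the inclusions of the two factors. Form a complex
$Y$ by gluing the two ends of $X\times[0,1]$ to $X\times X$ along $i$ and $j$.
Then $|Y|\leq M^2+M$. The map $X\times X\to BG$ induced by $\varphi$ extends over
$Y$, because conjugate homomorphisms induce freely homotopic maps. Now attach
$k$-cells to $Y$ along the classes
$$
i_*(x_l)\,j_*(y_l)\quad(1\leq l\leq t)
\qquad\mbox{and}\qquad
i_*(z_l)\quad(1\leq l\leq 2M),
$$
and call the result $Y'$. These classes are trivial in $BG$, so we obtain a map
$Y'\to BG$.

We claim that $i_*(D)$ is trivial in $\pi_{k-1}(Y')$. Since $i$ and $j$ are
freely homotopic in $Y'$, the homomorphisms $i_*,j_*:D\to\pi_{k-1}(Y')$ have the
same kernel $N$, and $N$ is $\pi$-invariant. Already in $X\times X$ the group
$i_*(\pi)$ acts trivially on $j_*(D)$, and $j_*(\pi)$ acts trivially on
$i_*(D)$. In $Y'$ we have $i_*(x_l)=j_*(y_l)^{-1}$. Therefore $i_*(\pi)$ fixes
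$i_*(x_l)$ and $j_*(\pi)$ fixes $j_*(y_l)$. In other words, $\pi$ fixes the
images of all the $x_l$ and all the $y_l$ in $D/N$, and so it acts trivially on
$D/N$. Thus $D/N$ is a quotient of $D_\pi$. Since every $z_l$ lies in $N$, we get
$N=D$, as claimed.

It follows that $i$ extends to a map $X'\to Y'$. The two compositions
$X'\to Y'\to BG$ and $X'\to BA\to BG$ agree on fundamental groups, so they are
homotopic. By Lemma~\ref{triangle}~a) we have $c_k(BG,X')\leq M$, and then by
Lemma~\ref{triangle}~c)
$$
c_k(BG,Y')\leq M+c_{k-1}(X')+c_{k-1}(Y')\leq M+|X|+|Y|\leq M^2+3M .
$$
Finally
$$
c_k(G)\leq c_k(BG,Y')+|Y'|\leq(M^2+3M)+(M^2+M)+t+2M,
$$
which is at most $\frac12c_k(A)+9M^2$.
\end{proof}

\section{Families of groups with multiplication}

Following Hepworth~\cite{He}, a \emph{family of groups with multiplication} is
a sequence of groups $G_0=1,G_1,G_2,\dots$ with injective homomorphisms
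$\oplus:G_p\times G_q\to G_{p+q}$, which are associative, have the element of
$G_0$ as a unit, and satisfy two further conditions:
\begin{itemize}
\item for all $p,q$ there is $\tau_{p,q}\in G_{p+q}$ such that
$\tau_{p,q}(x\oplus y)\tau_{p,q}^{-1}=y\oplus x$ for all $x\in G_p$ and
$y\in G_q$;
\item $(G_{p+q}\times G_s)\cap(G_p\times G_{q+s})=G_p\times G_q\times G_s$ in
$G_{p+q+s}$.
\end{itemize}
For $m\leq n$ we regard $G_m$ as the subgroup $G_m\times 1$ of $G_n$.

The \emph{splitting complex} $S_n$ has as its vertices of type $j$, for
$0<j<n$, the left cosets of $G_j\times G_{n-j}$ in $G_n$. Several cosets span a
simplex if they have an element in common. This is the realization of the
splitting poset of~\cite[Section 3]{He}. The group $G_n$ acts rigidly on $S_n$.
There is one orbit of simplices for each nonempty set of types
$j_1<\dots<j_p$, and its stabilizer is
$$
G_{j_1}\times G_{j_2-j_1}\times\dots\times G_{n-j_p}.
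$$
It follows that the link of a vertex of type $j$ is the join $S_j*S_{n-j}$. For
$J\subset\{1,\dots,n-1\}$ let $S_n(J)$ be the subcomplex spanned by the vertices
whose type is in $J$.

Let $\eta(Y)$ be the supremum of the integers $e$ such that $Y$ is
$(e-2)$-connected. Thus $\eta(\emptyset)=0$ and
$\eta(Y*Z)\geq\eta(Y)+\eta(Z)$. We will often use the following fact.
\begin{itemize}
\item[$(*)$] If $Y'$ is obtained from $Y$ by attaching cones over subcomplexes
with $\eta\geq e$, then $\eta(Y')\geq e$ if and only if $\eta(Y)\geq e$.
\end{itemize}
Indeed, we may take $e$ to be an integer, and then the inclusion $Y\to Y'$ is
$(e-1)$-connected.

The next lemma is a version of the rank selection theorem for Cohen--Macaulay
complexes (see~\cite{Bj}).

\begin{lemma}
\label{selection}
Suppose that $\eta(S_n)\geq\varepsilon(n-1)$ for all $n\geq 1$. Then
$\eta(S_n(J))\geq\varepsilon|J|$ for all $n$ and $J$.
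\end{lemma}
\begin{proof}
We use induction on $n$, and for fixed $n$ downward induction on $|J|$. If $J$
contains all types there is nothing to prove. Otherwise choose a type
$j\notin J$. The complex $S_n(J\cup\{j\})$ is obtained from $S_n(J)$ by attaching
cones over the links of the vertices of type $j$. Each of these links has the
form $S_j(J')*S_{n-j}(J'')$ with $|J'|+|J''|=|J|$, so it has
$\eta\geq\varepsilon|J|$. Now apply $(*)$.
\end{proof}

\begin{theorem}
\label{criterion}
Let $(G_n)$ be a family of groups with multiplication. Suppose that:

a) every $G_n$ is of type $F_\infty$;

b) there is $\varepsilon>0$ such that $\eta(S_n)\geq\varepsilon(n-1)$ for all
$n\geq 1$;

c) for each $k$, the number of generators of $H_k(G_n;\Z)$ is bounded
independently of $n$.

\noindent
Then $\sup_nc_k(G_n)<\infty$ for every $k$.
\end{theorem}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $k\geq 1$ and choose
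an integer $L$ with $\varepsilon L\geq k+1$. We write $O(1)$ for quantities
bounded independently of $n$. For $n>2L$ put
$$
n'=\lfloor n/2\rfloor+L<n
\qquad\mbox{and}\qquad
J=\{\lfloor n/2\rfloor+1,\dots,n'\}.
$$
By Lemma~\ref{selection} the complex $S_n(J)$ is $(k-1)$-connected.

Suppose first that $k=1$. Since $S_n(J)$ is connected, $G_n$ is generated by the
subgroups $G_j\times G_{n-j}$ with $j\in J$. By induction on $n$, it is generated
by the middle factors of the subgroups $G_i\times G_{2L}\times G_{n-2L-i}$,
where $0\leq i\leq n-2L$. Conjugation by $\tau_{n-1,1}$ carries each of these
middle factors to the next one. So $G_n$ is generated by $G_{2L}$ and one more
element, and $c_1(G_n)=O(1)$.

Now let $k\geq 2$. There are fewer than $2^L$ orbits of simplices in $S_n(J)$,
and each stabilizer is a product of at most $L+1$ members of the family. By the
induction hypothesis and Lemma~\ref{rebuild}~b), all stabilizers have
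$c_{k-1}=O(1)$. Put
$$
X=\bigsqcup_{j\in J}\big(BG_j\sqcup BG_{n-j}\big).
$$
Parts a) and c) of Lemma~\ref{rebuild}, together with
Lemma~\ref{triangle}~a), give $c_k(BG_n,X)=O(1)$. For $j\in J$ both $j$ and
$n-j$ are at most $n'$, so each of the two factors of $G_j\times G_{n-j}$ is
conjugate in $G_n$ to a subgroup of $G_{n'}$. Hence $X\to BG_n$ factors up to
homotopy through $BG_{n'}$. Lemma~\ref{triangle}~c) and the induction hypothesis
now give
$$
c_k(BG_n,BG_{n'})=O(1).
$$

If $n\geq 6L$ we can apply this twice. For $m=(n')'$ we obtain
$$
c_k(BG_n,BG_m)=O(1)\qquad\mbox{and}\qquad m\leq n/4+3L/2\leq n/2 .
$$
The two factors of $G_m\times G_m\subset G_n$ are exchanged by $\tau_{m,m}$.
Using hypothesis c), we conclude from Lemma~\ref{halving} that
$$
c_k(G_n)\leq\tfrac12\,c_k(G_m)+C,
$$
where $C$ does not depend on $n$. By hypothesis a) we may enlarge $C$ so that
$c_k(G_n)\leq 2C$ for $n<6L$. Then $c_k(G_n)\leq 2C$ for all $n$, by induction on
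$n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{others}]
These groups are of type $F_\infty$ (see~\cite{Iv,BS,CV}). Hepworth~\cite{He}
shows that each of the three sequences is a family of groups with
multiplication for which $S_n$ is $(n-3)$-connected; for $\GL_n(\Z)$ the
connectivity is due to Charney~\cite{Ch}. He also proves that this implies
$H_k(G_n;\F)\cong H_k(G_{2k+1};\F)$ for all $n\geq 2k+1$ and all fields $\F$.
Taking all prime fields, we see that for such $n$ the group $H_k(G_n;\Z)$ is
generated by $c_k(G_{2k+1})$ elements. So Theorem~\ref{criterion} and
Corollary~\ref{onecomplex} apply.
\end{proof}

\section{Building classifying spaces of mapping class groups}

In this section we prove Theorem~\ref{main}. By Corollary~\ref{onecomplex} it is
enough to fix $k\geq 1$ and to bound $c_k(\Mod(\Sigma^r_{g,b}))$ in terms of $k$
and $r$. Since all these groups are of type $F_\infty$, we may always ignore
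finitely many surfaces.

\subsection{Cutting off handles and punctures}

We treat two cases in parallel. In the \emph{handle case} our surfaces have no
punctures, the \emph{size} of a surface is its genus, and
$X_n=\Sigma^1_{n,0}$. In the \emph{puncture case} the size of a surface is its
number of punctures, and $X_n=\Sigma^1_{0,n}$. We put $G_n=\Mod(X_n)$, which is
$\Gamma_n$ in the first case and $B_n$ in the second.

Let $\Sigma$ be a connected surface with a distinguished closed interval $I$ in
its boundary. A \emph{summand} of size $u\geq 1$ is a subsurface $U\cong X_u$
whose boundary is the union of $I$ and a properly embedded arc with the same
endpoints. The closure $\Sigma_U$ of its complement is connected, and we take
the arc as its distinguished interval. Let $T(\Sigma)$ be the set of isotopy
classes of summands, ordered by inclusion. Let $T^\circ(X_n)\subset T(X_n)$
consist of the summands of size less than $n$.

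A system of pairwise disjoint, pairwise non-isotopic arcs is determined up to
isotopy by the classes of its members, and its stabilizer is the mapping class
group of the surface cut along it. Together with the change of coordinates
principle (see~\cite[Chapters 1--3]{FM}) this gives the following facts.
\begin{itemize}
\item $\Mod(\Sigma)$ acts transitively on the chains $U_1<\dots<U_p$ with given
sizes $u_1<\dots<u_p$. The stabilizer of such a chain is
\begin{equation}
\label{stabilizer}
G_{u_1}\times G_{u_2-u_1}\times\dots\times G_{u_p-u_{p-1}}
\times\Mod(\Sigma_{U_p}).
\end{equation}
\item The elements of $T(\Sigma)$ greater than $U$ form a copy of
$T(\Sigma_U)$. If $U$ has size $u$, the elements of $T^\circ(X_n)$ greater than
$U$ form a copy of $T^\circ(X_{n-u})$.
\end{itemize}

Divide the boundary of $X_1$ into two intervals, and form $X_n$ from $n$ copies
of $X_1$ by gluing the second interval of each copy to the first interval of the
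next. This makes $(G_n)$ a family of groups with multiplication. The
intersection condition follows from~(\ref{stabilizer}). The element
$\tau_{p,q}$ exchanges the copies of $X_p$ and $X_q$, pushed into the interior,
by a half twist of the complementary pair of pants. The splitting complex $S_n$
is the realization of $T^\circ(X_n)$.

We will deduce the connectivity of these posets from that of a simplicial
complex $W(\Sigma)$. In the puncture case its vertices are the isotopy classes
of arcs from the interior of $I$ to a puncture. In the handle case they are the
isotopy classes of the tethered chains of~\cite{HV}: pairs of curves which cross
once, joined by an arc to the interior of $I$. In both cases the simplices are
the disjoint systems. Let $\Sigma$ have size $n$. Then $W(\Sigma)$ is
$(n-2)$-connected in the puncture case, by Hatcher and
Wahl~\cite[Proposition 7.2]{HW}, and it is $\lfloor(n-3)/2\rfloor$-connected in
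the handle case, by the main theorem of Hatcher and Vogtmann~\cite{HV}. In both
cases
\begin{equation}
\label{tethers}
\eta(W(\Sigma))\geq n/2 .
\end{equation}

For $T^\circ(X_n)$ a better estimate than the following one is known
(see~\cite{GKR,He}), but we also need general $\Sigma$. The proof is a fibre
argument in the manner of Quillen~\cite{Qu}.

\begin{lemma}
\label{summands}
If $\Sigma$ has size $n$, then $\eta(T(\Sigma))\geq n/2$. Also
$\eta(T^\circ(X_n))\geq(n-1)/2$ for $n\geq 1$.
\end{lemma}
\begin{proof}
Let $Q=T(\Sigma)$ and $s=n$, or let $\Sigma=X_n$, $Q=T^\circ(X_n)$ and $s=n-1$.
We prove $\eta(Q)\geq s/2$ by induction on $s$. The case $s=0$ is trivial.

Let $P$ be the poset of simplices of $W(\Sigma)$ with at most $s$ vertices.
By~(\ref{tethers}), $\eta(P)\geq\min(n/2,s)\geq s/2$. For $\sigma\in P$, a
regular neighbourhood of $I\cup\sigma$ determines a summand $N(\sigma)\in Q$,
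whose size is the number of vertices of $\sigma$. We have $N(\sigma)\leq U$
exactly when $\sigma$ can be isotoped into $U$. Systems in $U$ which are isotopic
in $\Sigma$ are isotopic in $U$, so these simplices form a copy of $W(U)$.

Extend the orders of $P$ and $Q$ to $P\sqcup Q$ by declaring $\sigma<U$ whenever
$N(\sigma)\leq U$. The map $N$ defines an order-preserving retraction onto $Q$
with $\sigma<N(\sigma)$, so $P\sqcup Q$ is homotopy equivalent to $Q$. Now build
$P\sqcup Q$ from $P$ by adding the elements of $Q$ in order of decreasing size.
When a summand $U$ of size $u$ is added, we attach a cone over a copy of
$W(U)*Q_{>U}$. By~(\ref{tethers}) and the induction hypothesis, this join has
$\eta\geq u/2+(s-u)/2=s/2$. The lemma follows from $(*)$.
\end{proof}

\begin{corollary}
\label{basic}
The numbers $c_k(\Gamma_n)$ and $c_k(B_n)$ are bounded independently of $n$.
\end{corollary}
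\begin{proof}
Apply Theorem~\ref{criterion} with $\varepsilon=1/2$. Hypothesis c) holds because
$H_k(G_n;\Z)$ is finitely generated and is independent of $n$ for large $n$, by
the stability theorems of Harer and Arnold (both are proved in~\cite{HV}).
\end{proof}

\begin{corollary}
\label{bigsummands}
If $\Sigma$ has size $n\geq 2k+2$, then $\Mod(\Sigma)$ acts rigidly on a
$(k-1)$-connected complex with fewer than $2^{2k+2}$ orbits of cells, and every
stabilizer has the form~(\ref{stabilizer}) with $u_1\geq n-2k-1$.
\end{corollary}
\begin{proof}
Take the subposet of $T(\Sigma)$ consisting of the summands of size at least
$n-2k-1$. We recover $T(\Sigma)$ from it by adding the other summands $U$ in
order of decreasing size. Each time we attach a cone over $T(\Sigma_U)$, where
$\Sigma_U$ has size at least $2k+2$. By Lemma~\ref{summands} and $(*)$, the
subposet has $\eta\geq k+1$.
\end{proof}

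\subsection{Surfaces with boundary}

\begin{theorem}
\label{boundary}
For $r\geq 1$ the numbers $c_k(\Mod(\Sigma^r_{g,b}))$ are bounded in terms of $k$
and $r$.
\end{theorem}
\begin{proof}
First let $b=0$ and $g\geq 2k+2$. We apply Corollary~\ref{bigsummands} in the
handle case. Every stabilizer is a product of at most $2k+2$ groups $\Gamma_u$
and one group $\Mod(\Sigma^r_{h,0})$ with $h\leq 2k+1$. So the bound follows from
Corollary~\ref{basic} and Lemma~\ref{rebuild}.

Next let $b\leq 2k+1$. The subgroup of $\Mod(\Sigma^r_{g,b})$ which fixes every
puncture is normal of index $b!$. It is the quotient of
$\Mod(\Sigma^{r+b}_{g,0})$ by the central subgroup generated by $b$ boundary
twists~\cite[Section 3.6]{FM}. This central subgroup is free abelian, since
mapping class groups of surfaces with boundary are torsion free. So the bound
follows from the first case, the fibration~(\ref{central}) and
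Lemma~\ref{rebuild}~b).

Finally let $b\geq 2k+2$. We apply Corollary~\ref{bigsummands} in the puncture
case. Every stabilizer is a product of at most $2k+2$ braid groups and one group
$\Mod(\Sigma^r_{g,j})$ with $j\leq 2k+1$. The bound follows from the second
case, Corollary~\ref{basic} and Lemma~\ref{rebuild}.
\end{proof}

\subsection{Closed surfaces}

\begin{lemma}
\label{closed}
Suppose that $b\geq 1$ or $g\geq k+2$. Then $\Mod_{g,b}$ acts rigidly on a
$(k-1)$-connected complex, with a number of orbits of cells bounded in terms of
$k$. Every stabilizer has a normal subgroup of index at most $2^{k+1}(k+1)!$ of
the form $\Mod(\Sigma)/Z$. Here $Z$ is central and free abelian of rank at most
$k+1$, and for some $1\leq j\leq k+1$
$$
\Sigma=\Sigma^j_{g,b-j}\quad\mbox{if }b\geq 1,
\qquad\qquad
\Sigma=\Sigma^{2j}_{g-j,0}\quad\mbox{if }b=0 .
$$
\end{lemma}
\begin{proof}
If $b\geq 1$, let $K$ be the full simplex on the set of punctures. If $b=0$, let
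$K$ be the complex of systems of disjoint curves with connected complement,
which is $(g-2)$-connected by Harer~\cite{Ha1}. In both cases the group is
transitive on the simplices of each dimension. We use the barycentric
subdivision of the $k$-skeleton of $K$.

A cell is a flag of simplices. Let its largest member have $j$ vertices. The
stabilizer of the flag contains, as a normal subgroup of index at most $2^jj!$,
the group which fixes each of the $j$ punctures, respectively each of the $j$
curves with an orientation. This group is the image of $\Mod(\Sigma)$ under
capping, respectively regluing, the boundary components. The kernel is generated
by the $j$ boundary twists, respectively by the $j$ differences of the twists
about paired boundary components~\cite[Section 3.6]{FM}.
\end{proof}

By Theorem~\ref{boundary}, the fibration~(\ref{central}) and
Lemma~\ref{rebuild}~b), the stabilizers in Lemma~\ref{closed} have $c_k$ bounded
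in terms of $k$. By Lemma~\ref{rebuild}~a) the same is true of $\Mod_{g,b}$. This
completes the proof of Theorem~\ref{main}.

\section{Cohomology with twisted coefficients}

In this section we prove Theorem~\ref{twisted}. Extending scalars changes none
of the dimensions involved, so we assume that $\F$ is algebraically closed. All
modules are finite dimensional. We write $h^i=\dim H^i$ and
$h^{\leq i}=h^0+\dots+h^i$, and $h^{<i}=h^{\leq i-1}$. We fix $k\geq 1$. All
constants implied by $O(\cdot)$ depend only on $k$, and in particular not on
$\F$. Cellular cochains give
\begin{equation}
\label{linear}
h^{\leq k}(G;V)\leq c_k(G)\dim V .
\end{equation}

We need three standard facts; for the spectral sequences
see~\cite[Chapter VII]{Br}.
\begin{itemize}
\item[(A)] Let $G$ act rigidly on a $(k-1)$-connected complex. For $i\leq k$ the
group $H^i(G;V)$ injects into the equivariant cohomology of the complex. So the
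equivariant spectral sequence gives
$h^{\leq k}(G;V)\leq\sum_\sigma h^{\leq k}(G_\sigma;V)$. It also shows that the
kernel of $H^k(G;V)\to\bigoplus_vH^k(G_v;V)$ has dimension at most
$\sum_{\dim\sigma\geq 1}h^{<k}(G_\sigma;V)$.
\item[(B)] For a fibration $F\to E\to B$ with connected base, the Serre spectral
sequence gives $h^{\leq i}(E;V)\leq c_i(B)\,h^{\leq i}(F;V)$. It also shows that
the kernel of $H^k(E;V)\to H^k(F;V)$ has dimension at most
$c_k(B)\,h^{<k}(F;V)$.
\item[(C)] Let $G$ be finitely generated and perfect, and let $t_G(V)$ be the
number of trivial composition factors of $V$. Then
$t_G(V)\leq\dim V^G+\sum_Wh^1(G;W)$, where $W$ runs over the nontrivial
composition factors. This holds because $h^0-h^1$ is superadditive on short
exact sequences and $h^1(G;\F)=0$.
\end{itemize}
Recall that $\Gamma_g$ and $\Mod_{g,0}$ are perfect for $g\geq 3$
(see~\cite[Chapter 5]{FM}).

\subsection{Large subgroups}

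The surface $X_n=\Sigma^1_{n,0}$ is a row of $n$ handles, and any $a$ consecutive
handles support a copy of $\Gamma_a$. Put
$$
L=2k+2\qquad\mbox{and}\qquad q=4L+2 .
$$
We call a subgroup of $\Gamma_n$ \emph{large} if it is the product of the groups
supported on one, two or three disjoint intervals of handles, where each
interval has at least $n/4$ handles and at most $q$ handles are left out.

\begin{lemma}
\label{fixed}
If $P$ is large in $\Gamma_n$, then
$\dim V^P\leq\dim V^{\Gamma_n}+O(\dim V/n)$ for every $\Gamma_n$-module $V$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}
\label{onestep}
\dim V^R\leq\dim V^{\Gamma_n}+\frac{2}{a}\dim V
\end{equation}
if $R=\Gamma_a\times\Gamma_{n-a}$ with $0<a<n$, and also if $R=\Gamma_a$ with
$a=n-1\geq 1$.

Think of $X_n$ as a big rectangle in the plane with a small handle attached at
each of $n$ points. Every subdisc determines a subsurface, and hence a subgroup
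of $\Gamma_n$. For an arc $\alpha$ joining two of the points, let
$\Gamma(\alpha)$ be the subgroup determined by a thin neighbourhood of $\alpha$.
If an embedded path runs through all $n$ points, then the groups $\Gamma(\alpha)$
of its $n-1$ edges generate $\Gamma_n$. Indeed, after a change of coordinates
they contain the Lickorish twists, which generate $\Gamma_n$ (see~\cite{Jo} and
\cite[Chapter 4]{FM}).

Let $s=\lfloor(a+1)/2\rfloor\geq a/2$. Place $n-a-1$ of the points below the
horizontal axis. Place the other $a+1$ points at $(i,1)$ and $(i,2)$ for
$1\leq i\leq s$, with one more at $(0,2)$ if $a$ is even. Let
$\alpha_i=\{i\}\times[1,2]$. Let $\ell_i$ be obtained from the horizontal axis by
pushing a thin finger over the point $(i,1)$, so that $\ell_i$ crosses $\alpha_i$
once and misses the other $\alpha_j$. There are $a$ points above $\ell_i$ and
$n-a$ points below it. The two sides of $\ell_i$ determine a conjugate $R_i$ of
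$R$; when $R=\Gamma_{n-1}$ we use only the upper side.

We have $\Gamma(\alpha_i)\subset R_j$ for $j\neq i$. Moreover $\Gamma(\alpha_i)$
and $R_i$ generate $\Gamma_n$, because $\alpha_i$ extends to an embedded path
through all the points whose other edges miss $\ell_i$. (When $a=n-1$ none of
these other edges is below $\ell_i$.) Suppose that $v_j\in V^{R_j}$ and that
$\sum_jv_j$ is $\Gamma_n$-invariant. Then $v_i$ is fixed by $\Gamma(\alpha_i)$ as
well as by $R_i$, so it is $\Gamma_n$-invariant. Hence the $s$ subspaces
$V^{R_i}/V^{\Gamma_n}$ of $V/V^{\Gamma_n}$ are independent, which
proves~(\ref{onestep}).

A large subgroup is reached from $\Gamma_n$ in at most $q+2$ steps. Each step
splits one factor into two, or removes an end handle from one factor; removing
the first handle is conjugate to removing the last. At each step we
apply~(\ref{onestep}) to that factor, acting on the vectors fixed by the other
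factors. We always have $a\geq n/4$, and the lemma follows.
\end{proof}

Choose $N\in\{2,3\}$ different from the characteristic of $\F$, and put
$$
m=\lfloor n/N\rfloor-L .
$$
From now on $n$ is so big that $m-L\geq n/4\geq 3$. Let $P\cong\Gamma_m^N$ be the
subgroup supported on $N$ intervals of $m$ handles, where the first interval
starts at the first handle and consecutive intervals are separated by $L$
handles. It leaves out $n-Nm\leq 3L+2$ handles, so it is large.

\begin{lemma}
\label{restriction}
Let $V$ be a $\Gamma_n$-module, and let $E$ be the maximum of $h^{<k}(P';V)$ over
all large subgroups $P'$. Then the kernel of $H^k(\Gamma_n;V)\to H^k(P;V)$ has
dimension $O(E)$.
\end{lemma}
\begin{proof}
We pass from $\Gamma_n$ to $P$ by $N-1$ moves which remove $L$ consecutive
handles from the inside of a factor, followed by at most $L+2$ moves which remove
an end handle from a factor. It suffices to show that for each move the
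restriction map in degree $k$ has kernel of dimension $O(E)$.

Write the group before the move as $\Gamma_a\times Q$, where $\Gamma_a$ is the
factor concerned. We let it act on $S_a(J)$, with $Q$ acting trivially, where $J$
is a set of $L$ consecutive types chosen below. This complex is $(k-1)$-connected
by Lemmas~\ref{selection} and~\ref{summands}. Each stabilizer will have the form
$K\times P'$, where $K$ is a product of groups $\Gamma_u$ supported on at most $L$
handles in total, and $P'$ is obtained from a large subgroup containing $P$ by
removing at most $L$ end handles. By our choice of $q$ and $n$, the group $P'$ is
large. So (B) shows that $h^{<k}(K\times P';V)=O(E)$, and that the kernel of
$H^k(K\times P';V)\to H^k(P';V)$ has dimension $O(E)$.

To remove the last handle of $\Gamma_a$, take $J=\{a-L,\dots,a-1\}$. The
stabilizers are of the form $\Gamma_j\times K\times Q$ with $j\in J$. By (A) and
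the previous paragraph, the kernel of
$$
H^k(\Gamma_a\times Q;V)\to\bigoplus_{j\in J}H^k(\Gamma_j\times Q;V)
$$
has dimension $O(E)$. This map factors through $H^k(\Gamma_{a-1}\times Q;V)$,
which proves the claim for this move. The first handle is treated in the same
way, with $J=\{1,\dots,L\}$.

To remove the handles $m+1,\dots,m+L$ of $\Gamma_a$, take $J=\{m+1,\dots,m+L\}$.
The stabilizers are of the form $\Gamma_j\times K\times\Gamma_{a-j'}\times Q$ with
$j\leq j'$ in $J$. By (A), the classes which vanish on all the vertex stabilizers
$\Gamma_j\times\Gamma_{a-j}\times Q$ form a space of dimension $O(E)$. From each
vertex stabilizer we reach $\Gamma_m\times\Gamma_{a-m-L}\times Q$ by removing $L$
end handles. Each of these $L$ restriction maps therefore has kernel of dimension
$O(E)$, and the claim follows.
\end{proof}

\subsection{One boundary component}

Let $a_i(n)$ be the supremum of $h^i(\Gamma_n;V)/\dim V$ over the nontrivial
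irreducible $\Gamma_n$-modules $V$. Then $a_0(n)=0$, and $a_i(n)=O(1)$ for
$i\leq k$ by~(\ref{linear}) and Corollary~\ref{basic}. In the next proof we treat
products of permuted factors by Clifford theory and the K\"unneth formula, as is
done for finite groups in~\cite{GKKL2}.

\begin{theorem}
\label{irreducible}
We have $a_k(n)=O\big((\log n)^k/n\big)$ for $n\geq 2$.
\end{theorem}
\begin{proof}
We use induction on $k$. Put $\theta=(\log n)^{k-1}/n$, let $n$ be big as above,
and let $V$ be a nontrivial irreducible $\Gamma_n$-module.

Let $P'$ be a large subgroup. Its irreducible modules are tensor products of
irreducible modules of its factors. By the K\"unneth formula, the induction
hypothesis and~(\ref{linear}), every nontrivial irreducible $P'$-module $W$
satisfies $h^{<k}(P';W)=O(\theta\dim W)$. By Lemma~\ref{fixed} we have
$h^0(P';V)=O(\dim V/n)$. If $k\geq 2$, these two estimates and (C) give
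\begin{equation}
\label{trivialfactors}
t_{P'}(V)=O(\theta\dim V).
\end{equation}
We conclude that $E=O(\theta\dim V)$ in Lemma~\ref{restriction}. For $k=1$ this
is the estimate for $h^0$, and for $k\geq 2$ it follows by summing over
composition factors.

It remains to bound the image of $H^k(\Gamma_n;V)$ in $H^k(P;V)$. By change of
coordinates there is $\rho\in\Gamma_n$ which normalizes $P$ and permutes its $N$
factors cyclically. The image consists of $\rho$-invariant classes. For a module
$U$ over $\langle P,\rho\rangle$, let $\lambda(U)$ be the dimension of the
generalized eigenspace of $\rho$ on $H^k(P;U)$ for the eigenvalue $1$. By the long
exact sequence, $\lambda(V)\leq\sum_U\lambda(U)$, where $U$ runs over the
composition factors of $V$ as a $\langle P,\rho\rangle$-module.

By Clifford's theorem each such $U$ is a direct sum of irreducible $P$-modules
$W=W_1\otimes\dots\otimes W_N$, and the number $\nu$ of nontrivial tensor factors
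is the same for all of them. There are three cases.

If $\nu=0$, then $\lambda(U)\leq h^k(P;\F)\dim U$. For $k=1$ this is zero, because
$P$ is perfect. For $k\geq 2$ the total contribution of these $U$ is
$O(\theta\dim V)$, by~(\ref{trivialfactors}).

If $\nu\geq 2$, consider a nonzero term in the K\"unneth formula for $H^k(P;W)$.
Every nontrivial $W_i$ occurs in positive degree, and therefore in degree less
than $k$. So $\lambda(U)\leq h^k(P;U)=O(\theta\dim U)$.

If $\nu=1$, the K\"unneth formula gives
$h^k(P;U)\leq\big(a_k(m)+O(\theta)\big)\dim U$. Write
$U=U_1\oplus\dots\oplus U_N$, where $U_i$ is the sum of the irreducible
submodules on which the $i$-th factor of $P$ acts nontrivially. Then $\rho$
permutes the summands $H^k(P;U_i)$ of $H^k(P;U)$ cyclically. Hence, as an operator
on $H^k(P;U)$, it is conjugate to $\zeta\rho$ for every $N$-th root of unity
$\zeta$. There are $N$ distinct such roots in $\F$, so
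$\lambda(U)\leq h^k(P;U)/N$.

Adding everything up, we obtain
$$
a_k(n)\leq\frac{1}{N}\,a_k(m)+O(\theta).
$$
Put $f(n)=(n+q)\,a_k(n)$. Since $n-Nm\leq q$, we have $n+q\leq N(m+q)$, and so
$$
f(n)\leq f(m)+O\big((\log n)^{k-1}\big),\qquad\mbox{where } m\leq n/2 .
$$
After $O(\log n)$ such steps the argument of $f$ is bounded in terms of $k$, and
then $f=O(1)$. Hence $f(n)=O((\log n)^k)$.
\end{proof}

Now let $g\geq 3$, and let $V$ be any module over $G=\Gamma_g$. Summing over
composition factors and using (C), we get
\begin{equation}
\label{general}
h^k(G;V)\leq h^k(G;\F)\big(\dim V^G+a_1(g)\dim V\big)+a_k(g)\dim V .
\end{equation}
Since $h^k(G;\F)=O(1)$, this proves Theorem~\ref{twisted} for $\Gamma_g$.

\subsection{Closed surfaces}

By~(\ref{linear}) we may assume that $g$ is big compared to $k$. Let $V$ be a
nontrivial irreducible module over $\Mod_{g,0}$. Apply (A) to the action in
Lemma~\ref{closed}. Then apply (B) to the finite extensions which occur there and
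to the fibration~(\ref{central}). This bounds $h^{\leq k}(\Mod_{g,0};V)$ by a
constant times the largest of the numbers
$h^{\leq k}(\Mod(\Sigma^{2j}_{g-j,0});V)$ with $1\leq j\leq k+1$. Next apply (A)
and (B) to the actions of these groups given by Corollary~\ref{bigsummands} in
the handle case. We obtain
$$
h^{\leq k}(\Mod_{g,0};V)
=O\Big(\max_{g-3k-2\leq u<g}h^{\leq k}(\Gamma_u;V)\Big),
$$
where $\Gamma_u$ acts through an embedding of $\Sigma^1_{u,0}$ in the closed
surface. All such embeddings are equivalent, so we may assume that it acts
through the standard maps $\Gamma_u\subset\Gamma_g\to\Mod_{g,0}$.

The second of these maps is onto, so $V^{\Gamma_g}=0$. The subgroup $\Gamma_u$ is
large in $\Gamma_g$, so $\dim V^{\Gamma_u}=O(\dim V/g)$ by Lemma~\ref{fixed}.
Theorem~\ref{twisted} for $\Gamma_u$, in degrees $1,\dots,k$, now gives
$$
h^{\leq k}(\Mod_{g,0};V)=O\Big(\frac{(\log g)^k}{g}\dim V\Big).
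$$
We pass to arbitrary modules exactly as in~(\ref{general}). This completes the
proof of Theorem~\ref{twisted}.

\begin{remark}
We have not determined the best constants. Theorem~\ref{twisted} shows that in
large genus a nontrivial irreducible module has $\dim H^k(\Mod_{g,0};V)$ much
smaller than $\dim V$, so such modules impose almost no lower bound on the number
of cells. It would be interesting to know whether, for $g$ large compared to
$k$, the least number of $k$-cells is within an absolute constant of the bound
given by the Morse inequalities. We also do not know whether the factor
$(\log g)^k$ in Theorem~\ref{twisted} can be removed.
\end{remark}

\end{document}
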